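\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{A bounded number of spare colors forces a rainbow matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edge-disjoint matchings of size $n$ in a graph guarantee a rainbow matching of size $n$? Aharoni and Berger conjectured that $n+1$ are enough. Chakraborti and Loh disproved this, showed that $2n+o(n)$ are enough, and asked for the true value. We prove that the answer is $n+O(1)$, so the conjecture is correct up to an additive constant. The same holds in multigraphs of bounded multiplicity. Previously even $n+o(n)$ was known only for bipartite graphs. We also show that the constant cannot be smaller than $3$.
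\end{abstract}

\section{Introduction}

\subsection{State of the art}

A matching in an edge-colored graph is \emph{rainbow} if no two of its edges have the same color. A Latin square of order $n$ is a proper coloring of $K_{n,n}$ with $n$ colors, and its partial transversals are the rainbow matchings. The Ryser--Brualdi--Stein conjecture predicts one of size $n-1$, and one of size $n$ when $n$ is odd. Keevash, Pokrovskiy, Sudakov, and Yepremyan \cite{KPSY} reached size $n-O(\log n/\log\log n)$, and Montgomery \cite{M23} then reached $n-1$ for large $n$.

For a general family of matchings, there are two natural ways to add enough room for a rainbow matching of size $n$. The first is to keep $n$ colors and enlarge the color classes. Here classes of size $n+o(n)$ suffice \cite{P,GRWW,CPS}. The second, which is our subject, is to keep classes of size $n$ and add colors. Drisko \cite{D} and Aharoni and Berger \cite{AB} proved that $2n-1$ colors suffice in bipartite multigraphs. This is sharp, as one sees by taking $n-1$ copies of each perfect matching of the cycle $C_{2n}$. The analogue for general multigraphs is open.

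\begin{conjecture}[Bar\'at, Gy\'arf\'as, and S\'ark\"ozy \cite{BGS}]\label{bgs}
Any $2n$ matchings of size $n$ in a multigraph have a rainbow matching of size $n$. For odd $n$, so do any $2n-1$.
\end{conjecture}

It is known that $3n-2$ matchings suffice \cite{ABCHS}, and $3n-3$ if $n\ge3$ \cite{ABKK}. The cycle example depends on repeated edges, and Aharoni and Berger expected the factor $2$ to disappear without them. Their conjecture for graphs reads as follows.

\begin{conjecture}[Aharoni and Berger \cite{AB}]\label{ab}
Let $s\le t$. The union of $s+1$ edge-disjoint matchings of size $t$ contains a matching of size $t$ that meets at least $s$ of them.
\end{conjecture}

Let $f(n)$ be the largest number of edge-disjoint matchings of size $n$ with no rainbow matching of size $n$. Clearly $f(n)\ge n-1$, and the case $s=t=n$ of Conjecture~\ref{ab} says that $f(n)\le n$. Chakraborti and Loh \cite{CL} refuted this by showing that $f(n)\ge n+1$ for even $n$. They proved that $f(n)\le 2n+o(n)$, raised the problem of determining $f(n)$, and predicted that their lower bound is nearer the truth. Delcourt and Postle \cite{DP} gave another proof of the upper bound and improved it to $n+o(n)$ for bipartite graphs.

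\subsection{Main results}

Our main result determines $f(n)$ up to an additive constant.

\begin{theorem}\label{main}
For every $\mu\ge1$ there is a constant $C$ such that the following holds for all $n$. Let $G$ be a properly edge-colored multigraph of multiplicity at most $\mu$, with at least $n+C$ colors and at least $n$ edges of each color. Then $G$ has a rainbow matching of size $n$. In particular, $f(n)=n+O(1)$.
\end{theorem}

No assumption is made on the number of vertices or on the structure of $G$. Theorem~\ref{main} proves Conjecture~\ref{bgs}, with about half of the colors to spare, for bounded multiplicity and large $n$. It also shows that Conjecture~\ref{ab} is true with $s+C$ in place of $s+1$ whenever $t\le\mu s$. Indeed, repeat each of the $s+C$ matchings between $1$ and $\mu$ times to obtain $t+C$ colors, and note that a rainbow matching of size $t$ omits only $C$ of them. For Latin squares, the theorem gives partial transversals of size $n-O(1)$, which is Montgomery's theorem up to the value of the constant.

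The cycle example shows that $C$ must grow with $\mu$. For simple graphs we improve the lower bound of \cite{CL} for infinitely many $n$.

\begin{proposition}\label{lower}
If $n\ge16$ is a power of $2$, then $f(n)\ge n+2$.
\end{proposition}

Our constant $C$ is large, and we do not find the exact value of $f(n)$. Nor do we settle Conjecture~\ref{bgs} for unbounded multiplicity.

The proof of Theorem~\ref{main} has two parts. The first reduces an arbitrary $G$ to a nearly regular system with good expansion, removing all parity and space obstructions exactly. It uses an augmenting argument in the style of Aharoni, Berger, Chudnovsky, Howard, and Seymour \cite{ABCHS}, and a partition akin to the robust components of K\"uhn, Lo, Osthus, and Staden \cite{KLOS}. The second part is an absorption argument whose plan is due to Montgomery \cite{M23}. From his work we take the use of an identity color, of switchers between its edges, and of an addition step that releases colors from short cycles and spends them along paths. We construct the gadgets differently. Our switchers have bounded size and come from Janzer's method of counting closed walks with conflicts \cite{J}, and our absorbers come from the improved sunflower lemma \cite{ALWZ,BCW}.

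\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} lists the results that we quote. In Section~\ref{sec:bounds} we prove Proposition~\ref{lower} and deduce Theorem~\ref{main} from Theorem~\ref{core}, a statement about expanding systems. Section~\ref{sec:core} proves Theorem~\ref{core}.

\medskip
\noindent\textbf{Notation.} Multigraphs have no loops, and their multiplicity is the largest number of edges joining two vertices. We write $V(F)$ for the set of vertices covered by an edge or a set of edges $F$. For vertex sets $S,T$, we let $e(S,T)$ be the sum over $y\in T$ of the number of edges from $y$ to $S$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and the constants already fixed.

\section{Preliminaries}\label{sec:prelim}

We use the Chernoff bound in the following form. If $X$ is a sum of independent indicator variables with mean $\lambda$, then $\mathbb P[X\le\lambda/2]\le e^{-\lambda/8}$, and $\mathbb P[X\ge2\lambda']\le e^{-\lambda'/3}$ for all $\lambda'\ge\lambda$. We also need four other results.

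\begin{theorem}[Gallai--Edmonds, see \cite{LP}]\label{ge}
In a multigraph $\Gamma$, let $D$ be the set of vertices missed by some maximum matching, and let $A$ be the set of vertices outside $D$ with a neighbor in $D$. Each component of $\Gamma[D]$ has a perfect matching after the deletion of any one vertex. Every maximum matching matches all but one vertex of each such component internally, matches $A$ into $D$, and matches the vertices outside $A\cup D$ among themselves.
\end{theorem}

The next theorem belongs to the line of work of Molloy and Reed \cite{MR}. In this form it is a special case of a result of Delcourt and Postle.

\begin{theorem}[\cite{DP}]\label{nibble}
There is $\alpha\in(0,1/2)$ such that the following holds for large $\Delta$. A multihypergraph with edges of size at most $5$, degrees at most $\Delta$, and codegrees at most $\Delta^{2/3}$ has chromatic index at most $\Delta(1+\Delta^{-\alpha})$.
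\end{theorem}

A \emph{sunflower} is a family of sets whose pairwise intersections all equal one set, the \emph{kernel}. Removing the kernel from its members leaves the \emph{petals}.

\begin{theorem}[Bell, Chueluecha, and Warnke \cite{BCW}, following \cite{ALWZ}]\label{sunflower}
There is a constant $c_*$ such that, for $t,j\ge2$, any $(c_*t\log j)^j$ distinct sets of size $j$ include a sunflower with $t$ members.
\end{theorem}

\begin{lemma}[Montgomery \cite{M19}]\label{template}
For large $k$ there is a bipartite graph of maximum degree at most $100$, with classes $\mathcal X$ and $\mathcal Y\cup\mathcal Z$, where $|\mathcal X|=3k$ and $|\mathcal Y|=|\mathcal Z|=2k$, that has a perfect matching between $\mathcal X$ and $\mathcal Y\cup F$ for every $F\subseteq\mathcal Z$ of size $k$.
\end{lemma}

\section{Lower and upper bounds on the number of colors}\label{sec:bounds}

\subsection{Construction for Proposition~\ref{lower}}

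We use the coloring of a complete graph by a binary vector space, as in \cite{MM}.

\begin{proof}[{\bf Proof of Proposition~\ref{lower}}]
Let $2n=2^k$, and fix a subspace $\{0,a,b,a+b\}$ of $\mathbb F_2^k$ of dimension two. It has $n/2-1\ge(n-4)/4+3$ nonzero cosets. Let $K$ consist of $(n-4)/4$ of these cosets, together with pairs $\{u,u+a\}$, $\{v,v+b\}$, $\{w,w+a+b\}$ from three further ones. Then $K$ is a set of $n+2$ nonzero vectors with sum zero.

Join $x,y\in\mathbb F_2^k$ by an edge of color $x+y$ whenever $x+y\in K$. Each color has $n$ edges. The colors of a perfect matching add up to the sum of all vertices, which is zero. If the matching were rainbow, the two omitted colors would add up to zero, and so would be equal. This is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

A \emph{tagged graph} is a properly edge-colored multigraph in which each edge carries at most two \emph{tags}, and no two edges of one color share a tag. Its vertices, colors, and tags are its \emph{elements}. The \emph{support} of an edge consists of its ends, its color, and its tags. Degrees and codegrees of elements refer to the multihypergraph of supports. A \emph{packing} is a set of edges with pairwise disjoint supports.

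Suppose that we have disjoint vertex classes $Z_1,\dots,Z_r$ and an involution $i\mapsto i^*$ of the indices, where $i^*=i$ is allowed. The sets $Z_i\cup Z_{i^*}$ are the \emph{blocks}. A set of vertices is \emph{balanced} if it splits into pairs of the form $\{x,y\}$ with $x\in Z_i$ and $y\in Z_{i^*}$. Removing a balanced subset from a balanced set leaves a balanced set.

Given $B\ge1$, we always write $\beta=1/(10B)$. An \emph{$(n,B,\gamma,\e)$-system} is a tagged graph on $2n$ vertices, partitioned into nonempty classes as above, with the following properties.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} The vertex set is balanced, and every edge joins $Z_i$ to $Z_{i^*}$ for some $i$.
\item\label{A2} All codegrees are at most $B$.
\item\label{A3} There are at most $(1+\e)n$ colors. Every vertex and color has degree at least $(1-\e)n$, and every tag has degree at most $(1-\beta)n$.
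\item\label{A4} If $S\subseteq Z_i$ and $T\subseteq Z_{i^*}$ satisfy $|S|,|T|\ge\beta n$ and $|S|+|T|\ge|Z_i|-\gamma n$, then $e(S,T)\ge\gamma n^2$.
\end{enumerate}

\begin{theorem}\label{core}
For all $B\ge1$ and $0<\gamma\le\beta$ there are $\e>0$ and $C$ such that, for large $n$, every $(n,B,\gamma,\e)$-system with at least $n+C$ colors has a packing that covers all vertices.
\end{theorem}

In the rest of this section we assume Theorem~\ref{core}. Let $G$ be a properly edge-colored multigraph with $m=n+C$ colors and exactly $n$ edges of each color, where $n$ is large in terms of $C$. We add isolated vertices if needed, so that $G$ has at least $2n$ vertices.

A \emph{model} of $G$ is a tagged graph constructed as follows. Choose at most $2n$ vertices of $G$, and add new vertices to obtain a set $V$ of size $2n$. The vertices of $G$ outside $V$ are the tags. Each color $c$ covers as many tags as it misses vertices of $V$, so we may choose a bijection $\pi_c$ from the former to the latter. In each edge of color $c$, replace every end $x$ that is a tag by its \emph{substitute} $\pi_c(x)$, and attach the tag $x$ to the edge. Every color now forms a perfect matching of $V$. The original ends of an edge lie in its support, so a packing in the model gives a rainbow matching of $G$.

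\begin{lemma}\label{model}
Let $0<\sigma<1$, and let $G$ have multiplicity at most $\mu$. Then $G$ has a model satisfying one of the following.
\begin{enumerate}[(i)]
\item At most $3\sigma nm$ edges have tags, and the other edges form a tagged graph with codegrees at most $\mu$.
\item All codegrees are at most $\mu+\lceil60/\sigma\rceil$, and all tags have degree at most $(1-\sigma)m$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the vertices of $G$ in decreasing order of degree, and put $s=\lceil(2-\sigma)n\rceil$. If the $s$-th degree is at least $(1-\sigma)m$, let $V$ consist of the first $2n$ vertices. They account for at least $(2-3\sigma)nm$ of the degree sum $2nm$, so (i) holds.

Otherwise put only the first $s-1$ vertices of $G$ in $V$. Every tag has degree less than $(1-\sigma)m$, and every color covers more than $\sigma n$ tags. We choose the bijections one color at a time. Call a pair of vertices or tags \emph{saturated} if it lies in at least $60/\sigma$ supports of earlier colors. Each element is in at most $3m\sigma/60\le\sigma n/10$ saturated pairs.

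Choose $\pi_c$ to minimize the number of saturated pairs that lie in the support of an edge of color $c$ and include a substitute of that edge. Suppose that there is such a pair, in an edge $e$, and that it includes $u=\pi_c(x)$. Consider the tags $x'$ on edges $e'\ne e$ of color $c$. For at most $4\sigma n/10$ of them, $\pi_c(x')$ forms a saturated pair with an element of $e$. For at most $2\sigma n/10$ of them, $u$ forms a saturated pair with an element of $e'$. Some $x'$ is of neither kind, and exchanging $\pi_c(x)$ and $\pi_c(x')$ contradicts minimality.

Thus a saturated pair can reappear only as the two original ends of an edge of $G$, which happens at most $\mu$ times. This proves (ii).
\end{proof}

We will partition most of $V$ into classes, and we will need to leave a balanced set of exactly the right size. The next lemma does this using few colored edges. The vertex sets of $G$ and $\Phi$ may overlap in any way.

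\begin{lemma}\label{few}
Let $Z_1,\dots,Z_r$ be disjoint classes with an involution, and let $\Phi$ be the graph of all pairs $\{x,y\}$ with $x\in Z_i$ and $y\in Z_{i^*}$ for some $i$. Suppose that $\Phi$ has a matching of size $n-k$, and that $m>3(2r+1)k+5r^2$. Then there is a matching $Q\cup R$ of size $n$ such that $R\subseteq\Phi$, and $Q$ is a rainbow matching of $G$ with $|Q|\le(2r+1)k$.
\end{lemma}

\begin{proof}
Start with $Q=\emptyset$ and $|R|=n-k$. It suffices to show that, while $N=Q\cup R$ has size less than $n$, we can increase $|N|$ by one and increase $|Q|$ by at most $2r+1$. Start with $\Gamma=\Phi\cup Q$, on the union of the two vertex sets. As long as $N$ is a maximum matching of $\Gamma$, we add to $\Gamma$ one edge of a new color $c$, chosen as follows.

Let $D$ and $A$ be as in Theorem~\ref{ge}. Some edge $uv$ of color $c$ has $u$ in a component of $\Gamma[D]$ and $v$ outside both this component and $A$. Otherwise these odd components would remain components after adding the whole color class and deleting $A$, and there could be no matching larger than $N$. Add $uv$, and take a maximum matching of the old graph that misses $u$. If $v\notin D$, replace its edge at $v$ by $uv$. This exposes a vertex outside $D$. If $v\in D$, rematch the component of $v$ so as to miss $v$, dropping any edge from this component to $A$, and add $uv$. This gives a larger matching or exposes a vertex of $A$. So each added edge either increases the matching number or enlarges $D$.

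Consider a shortest $N$-alternating path in $\Gamma$ from an exposed vertex to a given end, where the type of the last edge is prescribed. For each $i$, it traverses at most two edges of $R$ from $Z_i$ to $Z_{i^*}$. Indeed, if $x_1y_1,x_2y_2,x_3y_3$ were three such edges in this order, the edge $y_1x_3\in\Phi$ would be a shortcut. So the path contains at most $2r$ edges of $R$.

While $N$ is maximum, $D$ is the set of ends of even alternating paths from exposed vertices. Suppose that $v\in V(R)\cap Z_i$ lies in $D$, and take a shortest such path to $v$. If $v'w'\in R$ is not on this path and $v'\in Z_i$, we can extend the path by $vw'$ and $w'v'$. Hence all but at most $4r$ vertices of $V(R)\cap Z_i$ lie in $D$. The exposed vertices lie in $D$ from the start, so $D$ grows at most $2|Q|+r(4r+1)$ times. There are therefore enough colors to continue until $N$ is not maximum. Augmenting along a shortest augmenting path loses at most $2r$ edges of $R$, so it increases the number of colored edges by at most $2r+1$. All colored edges of $\Gamma$ have distinct colors.
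\end{proof}

\begin{proposition}\label{reduce}
For every $B\ge1$ there is $\xi>0$ such that the following holds for every sufficiently large constant $C$ and all large $n$. Suppose that a model $H$ of $G$ has a subgraph $H^*$ with at least $(1-\xi)nm$ edges, with codegrees at most $B$, and with tags of degree at most $(1-1/B)m$. Then $G$ has a rainbow matching of size $n$.
\end{proposition}

\begin{proof}
Put $r_0=\lfloor2/\beta\rfloor$, choose $\rho_1\ll\rho_2\ll\dots\ll\rho_{r_0+1}\ll\beta$, and let $\xi=\rho_1/2$. Implicit constants in this proof depend only on $B$.

\medskip
\noindent\textbf{Step 1: the partition.} Consider a partition of $V$ into possibly empty classes, with an involution. An edge of $H$ \emph{conforms} if it lies in $H^*$ and joins $Z_i$ to $Z_{i^*}$ for some $i$. In this step $e(\cdot,\cdot)$ counts conforming edges. The \emph{defect} of the partition is the number of other edges of $H$. A class is \emph{large} if it has at least $\beta n$ vertices, and \emph{small} otherwise.

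Suppose that the defect is at most $\rho n^2$, where $\rho\le\rho_{r_0+1}$. Since $H$ is $m$-regular, the sizes of $Z_i$ and $Z_{i^*}$ differ by at most $2\rho n$. A vertex in a small class therefore has at most $2B\beta n\le m/5$ conforming edges. It follows that
\begin{equation}\label{small}
\text{the small classes contain at most $3\rho n$ vertices in total.}
\end{equation}
In particular, the involution maps large classes to large classes.

Choose $r$ maximal such that some partition has $r$ large classes and defect at most $\rho_rn^2$, and fix that partition. The trivial partition qualifies with $r=1$, and always $r\le r_0$. Put $\gamma_0=\rho_{r+1}/6$. We claim that, for $S\subseteq Z_i$ and $T\subseteq Z_{i^*}$,
\begin{equation}\label{expand}
|S|,|T|\ge\beta n/2\ \text{ and }\ |S|+|T|\ge|Z_i|-\gamma_0n\quad\Longrightarrow\quad e(S,T)\ge\gamma_0n^2.
\end{equation}
Suppose that $S,T$ violate this, and let $T'=Z_{i^*}\setminus T$. Then $e(S,T')\ge m|S|-(2\rho_r+\gamma_0)n^2$ and $|T'|\le|S|+(\gamma_0+2\rho_r)n$. Hence $|S|\le|T'|+2\gamma_0n$, and at most $4\gamma_0n^2$ conforming edges go from $T'$ to the complement of $S$. Fewer than $\gamma_0n^2$ go from $S$ to the complement of $T'$.

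Refine the partition by giving $v\in Z_j$ the label $(j,\one_S(v),\one_{T'}(v))$, with the involution $(j,a,b)^*=(j^*,b,a)$. The new defect is at most $(\rho_r+5\gamma_0)n^2\le\rho_{r+1}n^2$. By \eqref{small}, any union of new classes with at least $\beta n/4$ vertices includes a large one. This applies to every old large class. It also applies to both $S$ and $Z_i\setminus S$, because $|Z_i\setminus S|\ge|T|-3\gamma_0n$. So there are more than $r$ large classes, a contradiction. This proves \eqref{expand}.

\medskip
\noindent\textbf{Step 2: atypical vertices.} Put $\kappa=\sqrt{\rho_r}$. A vertex or color is \emph{typical} if at most $\kappa n$ of its edges do not conform. At most $2\kappa n$ vertices and $\kappa n$ colors are atypical, and all typical vertices lie in large classes. Define $\Phi$ as in Lemma~\ref{few}, using the typical vertices of the $r$ large classes. Any typical color shows that $\Phi$ has a matching of size at least $n-3\kappa n$.

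Lemma~\ref{few} gives a rainbow matching $Q$ of $G$ with $O(\kappa n)$ edges, and a balanced set $V'=V(R)$ of $2(n-|Q|)$ typical vertices that is disjoint from $V(Q)$. Declare the colors of $Q$, and the tags that are ends of its edges, to be \emph{used}. It remains to cover $V'$ by a packing of $H$ whose vertices lie in $V'$ and whose colors and tags are unused.

\medskip
\noindent\textbf{Step 3: atypical colors.} Suppose that there are $r$ unused atypical colors $c_1,\dots,c_r$. Start with any large class $Z_{i_0}$. For $s=1,\dots,r$, choose an edge $x_sy_s$ of $H$ of color $c_s$ with $x_s\in Z_{i_{s-1}}$, and define $i_s$ by $y_s\in Z_{i_s^*}$. We require these edges to form a packing with ends in $V'$ and with no used tags. This is possible because each color is a perfect matching of $V$, and only $O(\kappa n)$ vertices and tags are unavailable.

There are $a<b$ with $i_a=i_b$. The ends of the edges numbered $a+1,\dots,b$ form a balanced set, as we see by pairing $y_s$ with $x_{s+1}$ cyclically. Add these edges to $Q$, remove their ends from $V'$, and declare their colors and tags used. Repeat until fewer than $r$ atypical colors are unused. At most $\kappa n$ edges are added in total.

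\medskip
\noindent\textbf{Step 4: the remaining system.} Write $|V'|=2n'$. Keep the vertices of $V'$, the unused typical colors, and the conforming edges among them that have no used tag. There are between $n'+C-r$ and $n'+C$ colors. We have removed $O(\kappa n)$ elements, so by the codegree bound each remaining vertex and color has degree at least $n-O(\kappa n)$. Together with \eqref{expand}, this shows that we have an $(n',B,\gamma_0/2,O(\kappa))$-system. Since $\rho_r\ll\rho_{r+1}$, Theorem~\ref{core} applies once $C$ is large enough for each of the $r_0$ possible values of $r$. The resulting packing extends $Q$ to a rainbow matching of $G$ of size $n$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Let $\xi<1$ be given by Proposition~\ref{reduce} for $B=\mu$, and apply Lemma~\ref{model} with $\sigma=\xi/3$. In case (i), use Proposition~\ref{reduce} with $B=\mu$, where $H^*$ consists of the edges without tags. In case (ii), use it with $B=\mu+\lceil60/\sigma\rceil$ and $H^*=H$. This proves the theorem with some constant $C_0$ for all $n\ge n_0$. Since $3n-2$ colors always suffice \cite{ABCHS}, the constant $C=\max\{C_0,2n_0\}$ works for every $n$.
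\end{proof}

\section{Perfect packings in expanding systems}\label{sec:core}

We now prove Theorem~\ref{core}. Fix $B$ and $\gamma$, let $\alpha$ be as in Theorem~\ref{nibble}, and let $\ell\ge4/\gamma+6$ be a fixed even integer. Set
\[
\delta=(\gamma/2)^\ell,\qquad L=\ell^2+1,\qquad C=14L^2B,\qquad \eta=\frac{\alpha}{20L}.
\]
Let $\e$ be sufficiently small in terms of these constants, and let $n$ be large. Constants in $O(\cdot)$ depend only on $B$ and $\gamma$ unless we say otherwise, while constants in $\Omega(\cdot)$ may also depend on $\e$.

Let $H$ be an $(n,B,\gamma,\e)$-system with $m\ge n+C$ colors. Every vertex has at least $(1-\e)n/B\ge5\beta n$ distinct neighbors. So every class has at least $5\beta n$ vertices, and every color has at least $2\beta n$ edges in every block.

\subsection{Outline}

Suppose that the vertices and colors belong to an abelian group, and that the color of an edge is the sum of its ends. Then the sum of the colors in a packing is determined by the vertices it covers, so no structure can absorb an arbitrary set of leftover vertices. However, two edges of the same color have the same sum, and one may hope to exchange their vertex sets. We show that this can be done in every system, for almost all edges of some color. We call these edges \emph{free}, and build a structure that absorbs any suitable set of free edges of the correct size.

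After finding an almost perfect packing, we join the leftover vertices in pairs by short paths that alternate with free edges. The colors on these paths are taken from short cycles planted in advance. This uncovers too many free edges and leaves too many colors unused. We remove the excess by placing $L$ unused colors along a path and then joining its two ends. Joining costs a bounded amount that does not depend on the length of the path, so we make progress whenever $C$ colors are unused.

\subsection{Walks and almost perfect packings}

Let $\tau$ be either the identity map on the vertices, or the map that exchanges the ends of each edge of a matching of $H$ that misses at most $3\e n$ vertices. A \emph{$\tau$-walk} of length $k$ from $x$ to $y$ is a sequence of oriented edges $x_1y_1,\dots,x_ky_k$ with $x_1=x$, $y_k=y$, and $x_{s+1}=\tau(y_s)$. For the identity map this is an ordinary walk.

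If $x\in Z_i$, we call $y$ \emph{compatible} with $x$ if it lies in the class where such a walk must end. This class is $Z_i$ for ordinary walks of even length, and $Z_{i^*}$ in all other cases. A $\tau$-walk is \emph{simple} if the supports of its edges are disjoint, apart from the common ends of consecutive edges in an ordinary walk.

\begin{lemma}\label{walks}
Let $k\in\{\ell,\ell+1\}$, and let $y$ be compatible with $x$. The number of $\tau$-walks of length $k$ from $x$ to $y$ is at least $\delta n^{k-1}$ and is $O(n^{k-1})$. If $x\ne y$, then $O(n^{k-2})$ of them are not simple, and $O(n^{k-2})$ of them contain any given element other than $x$ and $y$.
\end{lemma}

\begin{proof}
For $S\subseteq Z_i$, let $\Gamma(S)$ be the set of vertices with at least $\gamma n/2$ edges to $S$. If $|S|\ge\beta n$, then \ref{A4} with $T=Z_{i^*}\setminus\Gamma(S)$ gives
\[
|\Gamma(S)|\ge\min\{|S|+\gamma n,\ |Z_i|-\beta n\}.
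\]
If $|S|\ge|Z_i|-2\beta n$, then \ref{A2} and \ref{A3} give $\Gamma(S)=Z_{i^*}$.

Let $T_1$ be the neighborhood of $x$, and put $S_{s+1}=\tau(T_s)$ and $T_{s+1}=\Gamma(S_{s+1})$. Applying $\tau$ loses at most $3\e n$ vertices. So the sizes of the sets $S_s$ grow by at least $\gamma n/2$ per step until they are within $2\beta n$ of the size of the class, and they stay in that range afterwards. Hence $T_k$ is a whole class. Building the walk backwards from $y$ gives at least $(\gamma n/2)^{k-1}$ walks.

A walk is determined by $y_1,\dots,y_{k-1}$ up to $O(1)$ choices. Prescribing an inner vertex, or forcing two vertices to coincide, removes one of these degrees of freedom. For colors and tags, reveal the walk from both ends towards an edge that is not involved in the condition. By \ref{A2}, an edge with a known end and a known color or tag has $O(1)$ choices. Thus prescribing a color or tag, or repeating one that has already been revealed, also removes a degree of freedom.
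\end{proof}

\begin{lemma}\label{almost}
Let $H'$ be obtained from $H$ by deleting at most $n/\log n$ vertices and colors, together with their edges and possibly further edges. Suppose that each remaining vertex and color loses at most $n/\log n$ edges, that $V(H')$ is balanced and has size $2n'$, and that $H'$ has $m'\ge n'$ colors. Then $H'$ has a packing of size at least $n'-n^{1-\alpha}$.
\end{lemma}

\begin{proof}
All classes and edges in this proof are those of $H'$. We first find a fractional packing that covers every vertex exactly. The \emph{load} of an element under a weighting of the edges is the total weight of the edges whose support contains it.

Let $x\in Z_i$ and $y\in Z_{i^*}$. Only $o(n^\ell)$ of the ordinary walks of length $\ell+1$ from $x$ to $y$ in $H$ use a deleted edge, so at least $\delta n^\ell/2$ of them lie in $H'$. Choose one uniformly, give its edges the weights $+1,-1,\dots,+1$, and let $\psi_{xy}$ be the expected weighting. Its vertex loads are $\one_x+\one_y$. Every edge $e$ lies in $O(n^\ell)$ walks of length $\ell+1$ in total, so $\sum_{x,y}|\psi_{xy}(e)|=O(1)$.

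Let $b$ be a real function on the vertices whose averages $\bar b_i$ on the classes satisfy $\bar b_i=\bar b_{i^*}$. Define
\[
\Psi(b)=\sum_i\frac1{|Z_i|}\sum_{x\in Z_i,\ y\in Z_{i^*}}\bigl(b(x)-\bar b_i/2\bigr)\psi_{xy}.
\]
The map $\Psi$ is linear, the vertex loads of $\Psi(b)$ are $b$, and $|\Psi(b)(e)|=O(\|b\|_\infty/n)$ for every edge $e$.

Let $E_c$ be the set of edges of color $c$, and let $h_c$ be the indicator function of the vertices that it misses. By \ref{A1}, $\Psi(h_c)$ is defined. For a real vector $\lambda$ indexed by the colors, put
\[
w_\lambda=\frac1{n'}\sum_c\lambda_c\bigl(\one_{E_c}+\Psi(h_c)\bigr).
\]
Every vertex has load $\sum_c\lambda_c/n'$, so the total weight is $\sum_c\lambda_c$. Each vertex is missed by at most $3\e n$ colors, so $\|\sum_c\lambda_ch_c\|_\infty\le3\e n\|\lambda\|_\infty$. Therefore
\[
w_\lambda(e)=\bigl(\lambda_c+O(\e)\|\lambda\|_\infty\bigr)/n'\qquad\text{for }e\in E_c.
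\]
The linear map taking $\lambda$ to the vector of color loads is thus within $O(\e)$ of the identity in the $\ell_\infty$ operator norm. We can therefore choose $\lambda$ so that every color has load $n'/m'$, and then $\lambda_c=1+O(\e)$ for all $c$. The total weight is $n'$, every vertex has load $1$, and every edge has weight $(1+O(\e))/n$. By \ref{A3}, every tag has load at most $1$.

Take $\lfloor n^2w_\lambda(e)\rfloor$ copies of the support of each edge $e$. The resulting multihypergraph has degrees at most $n^2$, codegrees at most $2Bn$, and at least $n^2(n'-2)$ edges. By Theorem~\ref{nibble}, it has a matching of size at least $(n'-2)/(1+n^{-2\alpha})\ge n'-n^{1-\alpha}$.
\end{proof}

\subsection{Switchers}

A set $X$ of elements is \emph{exact} if there is a packing whose supports lie in $X$ and which uses every vertex and color of $X$. Tags may be left over. A union of disjoint exact sets is exact. A \emph{switcher} for two disjoint edges $e,f$ is a set $X$ of elements, disjoint from $V(e)\cup V(f)$, such that both $X\cup V(e)$ and $X\cup V(f)$ are exact.

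Put $k=\lceil4\ell/\eta\rceil+1$ and $K=20k(\ell+1)$. Two distinct edges of the same color in the same block form a \emph{bad pair} if there is a set $U$ of at most $n^{1-\eta}$ elements that meets every switcher for them of size at most $K$.

\begin{lemma}\label{bad}
There are $o(n^3)$ bad pairs.
\end{lemma}

\begin{proof}
Suppose that there are at least $\theta n^3$ bad pairs, for a fixed $\theta>0$. In this proof, implicit constants may depend on $\theta$. For each bad pair $\{e,f\}$ fix a set $U_{ef}$ as in the definition.

A \emph{frame} $g$ consists of two distinct edges $e=uv$ and $f=u'v'$ of one color $c$, with $u,u'$ in the same class, together with ordinary walks $P$ from $u$ to $u'$ and $P'$ from $v$ to $v'$, both of length $\ell$. We require these $2\ell+2$ edges to form a cycle on which no tag is repeated, and on which the only repeated color is that of $e$ and $f$. Let $[g]$ be the union of their supports.

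The color sequences of $P$ and $P'$ are the \emph{left node} and the \emph{right node} of $g$. We regard frames as the edges of a bipartite multigraph on at most $N=2(2n)^\ell$ nodes. When we use a node as a set, we mean its set of colors.

A node $\omega$ lies in $O(n^{\ell+1})$ frames. Indeed, if $\omega$ is a left node, then $u$ determines $P$, next $c$ determines $e$ and $f$, and there are $O(n^{\ell-1})$ choices for $P'$. Moreover,
\begin{equation}\label{spread}
\text{for each element }z\notin\omega,\text{ only }O(n^\ell)\text{ frames }g\text{ at }\omega\text{ have }z\in[g].
\end{equation}
If $z$ is a vertex or tag of $P$, there are $O(1)$ choices for $u$. If not, and $z$ is in the support of $e$ or $f$, there are $O(1)$ choices for $c$ given $u$. In the remaining case, Lemma~\ref{walks} leaves $O(n^{\ell-2})$ choices for $P'$. Right nodes are symmetric.

Keep only the frames for which $\{e,f\}$ is bad and the elements of $P$ and $P'$, other than $u,v,u',v'$, avoid $U_{ef}$. By Lemma~\ref{walks}, there are $\Omega(n^{2\ell+1})$ such frames. Pass to a subgraph with minimum degree $d=\Omega(n^{\ell+1})$. Its maximum degree is $O(d)$. For each of its frames, put $U_g=U_{ef}\cup[g]$.

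\medskip
\noindent\textbf{Finding a cycle of disjoint frames.} We use the counting argument of Janzer \cite{J}. Let $w_j(\omega,\omega')$ be the number of walks of length $j$ between two nodes, and let $W_{2j}=\sum_{\omega,\omega'}w_j(\omega,\omega')^2$ be the number of closed walks of length $2j$. Call a closed walk $\omega_0,g_1,\omega_1,\dots,g_{2k},\omega_{2k}=\omega_0$ \emph{spoiled} if $[g_1]\setminus\omega_1$ meets $U_{g_b}$ for some $2\le b\le k+1$. Put $t=n^{\eta/2}/d$.

First count the spoiled walks with $w_{k-1}(\omega_0,\omega_{k+1})\le t\,w_k(\omega_1,\omega_{k+1})$. Choose the part from $\omega_1$ to $\omega_{k+1}$. By \eqref{spread}, there are then $O(n^{-\eta}d)$ choices for $g_1$, and at most $t\,w_k(\omega_1,\omega_{k+1})$ choices for the rest. This gives $O(n^{-\eta/2})W_{2k}$ walks.

For the other spoiled walks, first choose the part of length $k-1$ from $\omega_{k+1}$ to $\omega_0$. There are $O(d)$ choices for $g_1$, and at most $w_{k-1}(\omega_0,\omega_{k+1})/t$ choices for the rest. This gives $O(d^2n^{-\eta/2})W_{2k-2}$ walks. Now $W_{2j}$ is the sum of the $2j$-th powers of the adjacency eigenvalues, and the largest eigenvalue is at least $d$. By H\"older's inequality,
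\[
W_{2k-2}\le N^{1/k}W_{2k}^{1-1/k}\le N^{1/k}W_{2k}/d^2=O(n^{\eta/4})W_{2k}/d^2.
\]
So $o(W_{2k})$ closed walks are spoiled, and we may fix one for which no rotation or reflection is spoiled.

Let $I(g)$ be $[g]$ with the colors of its two nodes removed. For our closed walk, $I(g_a)$ avoids $U_{g_b}$ whenever $a\ne b$, and $\omega_a$ avoids $U_{g_b}$ whenever $b\not\equiv a,a+1\pmod{2k}$. In particular, the $2k$ sets $I(g_a)$ and the $2k$ nodes are pairwise disjoint.

\medskip
\noindent\textbf{Assembling a switcher.} For a left node $\omega$, let $\omega^+$ and $\omega^-$ be its colors in odd and even positions, respectively. For right nodes, reverse this convention. Consider a frame $g$ with left node $\omega$ and right node $\omega'$. Let $J(g)$ consist of the inner vertices and the tags of $P$ and $P'$. The odd edges of these two walks, and their even edges, show that
\begin{equation}\label{open}
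J(g)\cup V(e)\cup\omega^+\cup\omega'^-\quad\text{and}\quad J(g)\cup V(f)\cup\omega^-\cup\omega'^+\quad\text{are exact.}
\end{equation}
Add $f$ to the first packing and $e$ to the second. We find that both $I(g)\cup\omega^+\cup\omega'^-$ and $I(g)\cup\omega^-\cup\omega'^+$ are exact, a statement that is symmetric in the two nodes.

Now let $e,f,\omega,\omega'$ belong to $g_{2k}$, so that $\omega,\omega'$ are $\omega_0,\omega_{2k-1}$ in some order. Put
\[
Y=I(g_1)\cup\dots\cup I(g_{2k-1})\cup\omega_1\cup\dots\cup\omega_{2k-2}.
\]
We may give every $g_a$ with $a<2k$ the colors $\omega_{a-1}^+\cup\omega_a^-$, or give every one of them the colors $\omega_{a-1}^-\cup\omega_a^+$. Hence $Y\cup\omega^+\cup\omega'^-$ and $Y\cup\omega^-\cup\omega'^+$ are exact. By \eqref{open}, the set $Y\cup J(g_{2k})\cup\omega\cup\omega'$ is a switcher for $e,f$. It has size at most $K$ and avoids $U_{ef}$, a contradiction.
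\end{proof}

By Lemma~\ref{bad}, we may fix a color with $o(n^2)$ bad pairs. Its edges that lie in at most $\beta n/2$ bad pairs are called \emph{free}. The free edges miss at most $3\e n$ vertices, and each block contains at least $\beta n$ of them. From now on, $\tau$ exchanges the ends of each free edge. We use free edges only as pairs of vertices, and their color remains an ordinary color.

\begin{lemma}\label{switch}
For any distinct free edges $e,e'$ in the same block and any set $U$ of at most $n^{1-\eta}/2$ elements, there is a switcher for $e,e'$ of size $O(1)$ that avoids $U$.
\end{lemma}

\begin{proof}
At least $\beta n-2$ other edges $f$ of the same color in this block form a bad pair with neither $e$ nor $e'$. Choose one whose ends avoid $U$. Take a switcher $X$ for $e,f$ avoiding $U\cup V(e')$, and a switcher $X'$ for $f,e'$ avoiding $U\cup X\cup V(e)$, each of size at most $K$. Then $X\cup V(f)\cup X'$ is a switcher for $e,e'$.
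\end{proof}

\subsection{Absorbers, cycles, and chains}

For distinct $x\in Z_i$ and $y\in Z_{i^*}$, an \emph{$x,y$-connector} is a simple $\tau$-walk of length $\ell$ from $x$ to $y$. It is a packing that covers $x$, $y$, and the vertices of $\ell-1$ free edges of the same block. Lemma~\ref{walks} gives the following.
\begin{enumerate}[label=\textbf{B\arabic*}]
\item\label{B1} If $|U|\le2\e n$, then at least $\delta n^{\ell-1}/2$ of the $x,y$-connectors avoid $U\setminus\{x,y\}$.
\end{enumerate}

\begin{lemma}\label{absorber}
Let $e_1,\dots,e_t$ be distinct free edges in one block, where $1\le t\le100$, and let $|U|\le n^{1-\eta}/4$. There is a set $X$ of $O(1)$ elements, avoiding $U$ and every $V(e_i)$, such that $X\cup V(e_i)$ is exact for each $i$.
\end{lemma}

We call such a set an \emph{absorber} for $e_1,\dots,e_t$.

\begin{proof}
Add the vertices of $e_1,\dots,e_t$ to $U$. A \emph{ring} is an oriented free edge $xy$ of this block together with an $x,y$-connector. It gives a packing of $\ell$ edges on the vertices of $\ell$ free edges. By \ref{B1}, at least $\beta\delta n^\ell/4$ rings avoid $U$. By Lemma~\ref{walks}, each element lies in $O(n^{\ell-1})$ rings.

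Let $q$ be a large constant, and put $j=q\ell$. Call a $q$-tuple of rings avoiding $U$ \emph{generic} if the rings share no element, and no edge of $H$ whose color appears in the tuple joins two different rings. A uniformly random tuple is generic with probability $1-o(1)$. Indeed, given two disjoint rings, there are $O(1)$ edges between them, and a third ring is unlikely to use one of their colors. Given one ring, its colors join it to $O(1)$ vertices, and a second ring is unlikely to contain one of these.

For a generic tuple, the set of all its vertices and the set of all its colors determine the vertex sets of the individual rings. These are the components formed, on those vertices, by the free edges and the edges with those colors. So at most $q!\,((2\ell)!\,B^\ell)^q$ generic tuples have any given vertex set and color set. There are at most $(2n)^j/j!$ color sets. Consequently some color set $D$ occurs with at least
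\[
\frac{j!}{q!\,K_1^q}\ge\bigl(\sqrt j/K_2\bigr)^j
\]
different sets of $j$ free edges. Here $K_1$ and $K_2$ do not depend on $q$, and we used $q!\le j^{j/2}$. For large $q$, Theorem~\ref{sunflower} gives a sunflower with $100$ members among these sets. Keep $t$ of them, with petals $P_1,\dots,P_t$ of a common size $h\ge1$. Let $X_0$ consist of $D$, the vertices of the kernel, and the tags of the $t$ corresponding packings. Then $X_0\cup V(P_i)$ is exact for each $i$.

Write $P_i=\{f_{i,1},\dots,f_{i,h}\}$, and choose further free edges $g_2,\dots,g_h$ in the block that avoid $U$ and the sunflower. By Lemma~\ref{switch}, choose switchers $X_{i,1}$ for $f_{i,1},e_i$, and $X_{i,s}$ for $f_{i,s},g_s$ when $s\ge2$. We take them to be disjoint from each other, from $U$, and from everything chosen so far. Let $X$ be the union of $X_0$, all the switchers, and the vertices of all $f_{i,s}$ and $g_s$.

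To see that $X\cup V(e_i)$ is exact, assign $P_i$ to $X_0$, assign $e_i$ to $X_{i,1}$, and assign $g_s$ to $X_{i,s}$ for $s\ge2$. For $i'\ne i$, assign each $f_{i',s}$ to $X_{i',s}$.
\end{proof}

Call a color \emph{plantable} if at most $\beta n$ of its edges join the two ends of a free edge. By \ref{A2}, all but $O(1)$ colors are plantable. An \emph{$a$-cycle} is a packing of $\ell+1$ edges, one of which has color $a$, that covers exactly the vertices of $\ell+1$ free edges of one block.
\begin{enumerate}[label=\textbf{B\arabic*},start=2]
\item\label{B2} If $a$ is plantable and $|U|\le\e n$, then every block contains an $a$-cycle avoiding $U\setminus\{a\}$.
\end{enumerate}
Indeed, the block has an edge $xy$ of color $a$ such that $\tau(x)$ and $\tau(y)$ are defined, $\tau(x)\ne y$, and its tags and these four vertices avoid $U$. By \ref{B1}, we can complete it with a connector from $\tau(x)$ to $\tau(y)$.

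For a set $D$ of colors, a \emph{$D$-chain} consists of distinct free edges $x_0y_0,\dots,x_Ly_L$ and a packing of $L$ edges $y_{s-1}x_s$ with colors in $D$. Its \emph{ends} $x_0$ and $y_L$ are not covered by the packing. If $x_0\in Z_i$, then $y_L\in Z_{i^*}$.
\begin{enumerate}[label=\textbf{B\arabic*},start=3]
\item\label{B3} If $|D|=C$ and $|U|\le\e n$, then every block contains a $D$-chain whose vertices and tags avoid $U$.
\end{enumerate}
To prove this, choose $y_0$ uniformly from a class of the block, and choose $c_1,\dots,c_L\in D$ uniformly and independently. Put $x_0=\tau(y_0)$. Let $x_s$ be the neighbor of $y_{s-1}$ in color $c_s$, and put $y_s=\tau(x_s)$.

For fixed colors, each of these steps is an injective partial map, and each tag lies on at most one edge of color $c_s$. So only $O(\e n)$ choices of $y_0$ lead to an undefined step, or to a vertex or tag in $U$. Given the earlier steps, \ref{A2} shows that at most $7LB$ choices of $c_s$ repeat an earlier vertex, color, or tag. The probability of failure is thus at most $O(\e)+7L^2B/C<1$.

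\subsection{Completing the packing}

\begin{proof}[{\bf Proof of Theorem~\ref{core}}]
We index the blocks by $j$, and put $p=n^{-2\eta}$.

\medskip
\noindent\textbf{Step 1: random reserves.} Make the following choices independently. \emph{Reserve} each tag with probability $p$. Put each free edge of block $j$ in $W_j$ with probability $p$. Assign each plantable color to at most one of the sets $S_j$, with probability $p^2$ for each $j$.

A connector in block $j$ is \emph{reserved} if its free edges lie in $W_j$, its colors lie in $S_j$, and its tags are reserved. A chain in block $j$ is \emph{reserved} if its free edges lie in $W_j$ and its tags are reserved. We claim that, with high probability, all of the following hold.
\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} Each $k_j:=|W_j|$ lies between $\beta pn/2$ and $2pn$, and $|S_j|=O(p^2n)$. Each vertex and color lies in $O(pn)$ edges with a reserved tag.
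\item\label{C2} Any distinct $x\in Z_i$ and $y\in Z_{i^*}$ have at least $n^{1-\alpha/2}$ reserved connectors that are disjoint apart from $x$ and $y$.
\item\label{C3} For any set $D$ of $C$ colors, each block has at least $n^{1-\alpha/2}$ reserved $D$-chains that share no vertex or tag.
\item\label{C4} For any plantable color $a$, each block has $\Omega(n)$ $a$-cycles without reserved tags that are disjoint apart from $a$.
\item\label{C5} Any nonempty set of at most $100$ free edges in one block has $\Omega(n^{1-\eta})$ disjoint absorbers without reserved tags.
\end{enumerate}
Property \ref{C1} follows from the Chernoff bound and \ref{A2}. For the others, we first fix families greedily, before making the random choices. By \ref{B1}--\ref{B3}, for each task there are $\Omega(n)$ connectors, cycles, or chains that are disjoint in the stated sense, and the connectors can be taken to use only plantable colors. By Lemma~\ref{absorber}, there are $\Omega(n^{1-\eta})$ disjoint absorbers.

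Each of these connectors or chains is reserved with probability at least $p^{4L}=n^{-2\alpha/5}$. Each cycle or absorber has no reserved tag with probability $1-o(1)$. These events are independent within each family, and there are polynomially many families. The claim follows from the Chernoff bound and the union bound. Fix an outcome satisfying \ref{C1}--\ref{C5}.

\medskip
\noindent\textbf{Step 2: the absorbing structure.} For every $j$ and $a\in S_j$, use \ref{C4} to \emph{plant} an $a$-cycle in block $j$. We choose these cycles to be disjoint, and to avoid the reserved tags, all the sets $V(W_{j'})$, and all colors of $\bigcup_{j'}S_{j'}$ other than their own color $a$.

The planted cycles of block $j$ cover $O(p^2n)\le k_j$ free edges. Let $\mathcal Z_j$ be a set of $2k_j$ free edges of block $j$ that includes these edges and $W_j$. Let $\mathcal Y_j$ be a set of $2k_j$ other free edges of the block. Take the graph of Lemma~\ref{template} with classes $\mathcal X_j$ and $\mathcal Y_j\cup\mathcal Z_j$.

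For each vertex of each $\mathcal X_j$, use \ref{C5} to choose an absorber for its neighborhood. We take these absorbers to be disjoint from each other, from the reserved tags, from the planted cycles, and from all the sets $V(\mathcal Y_{j'}\cup\mathcal Z_{j'})$. This is possible because, apart from reserved tags, only $O(n^{1-2\eta})$ elements need to be avoided. Let $A_j$ be the union of $V(\mathcal Y_j)$ and the absorbers chosen for $\mathcal X_j$. By Lemma~\ref{template},
\begin{equation}\label{absorb}
A_j\cup V(F)\text{ is exact for every }F\subseteq\mathcal Z_j\text{ with }|F|=k_j.
\end{equation}

\medskip
\noindent\textbf{Step 3: an almost perfect packing.} Delete from $H$ the reserved tags, the elements of the planted cycles, and the sets $A_j\cup V(W_j)$, together with all edges whose supports meet them. By \eqref{absorb} and \ref{A1}, the deleted vertices form a balanced set, and we delete exactly half as many colors as vertices. By \ref{A2} and \ref{C1}, every remaining vertex and color loses $O(pn)$ edges. Lemma~\ref{almost} gives a packing of the remainder that misses at most $n^{1-\alpha}$ pairs of vertices. The missed vertices form a balanced set, so we split them into \emph{leftover pairs} $\{x,y\}$ with $x\in Z_i$ and $y\in Z_{i^*}$.

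Let $\mathcal P$ be the union of this packing and the planted cycles. For each block we maintain a set $F_j\subseteq\mathcal Z_j$ of \emph{open} free edges, starting with $F_j=W_j$. Between operations, the vertices of $H$ will be partitioned into those covered by $\mathcal P$, those in the sets $A_j$, those in the sets $V(F_j)$, and those in leftover pairs. A color is \emph{spare} if it lies neither in $\mathcal P$ nor in any $A_j$. By \eqref{absorb}, the number of colors in $A_j$ is $k_j$ more than half its number of vertices. Hence the number of spare colors is
\begin{equation}\label{count}
(m-n)+\#\{\text{leftover pairs}\}+\sum_j(|F_j|-k_j).
\end{equation}
We will always have $|F_j|\ge k_j$ between operations, so there will be at least $C$ spare colors.

\medskip
\noindent\textbf{Step 4: joining.} To \emph{join} two uncovered vertices $x\in Z_i$ and $y\in Z_{i^*}$ of block $j$, choose a reserved $x,y$-connector that, apart from $x$ and $y$, avoids the elements of all connectors and chains chosen earlier. Each of its $\ell$ colors $a\in S_j$ still lies on its planted $a$-cycle. Remove these $\ell$ cycles from $\mathcal P$, and add their $\ell(\ell+1)$ free edges to $F_j$. Then add the connector to $\mathcal P$, and remove its $\ell-1$ free edges from $F_j$. The result is a packing that also covers $x$ and $y$, and $|F_j|$ has increased by $\ell^2+1$.

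Join all leftover pairs. Afterwards each $|F_j|-k_j$ is nonnegative and is $O(n^{1-\alpha})$.

\medskip
\noindent\textbf{Step 5: spending spare colors.} Suppose that $|F_j|>k_j$. By \eqref{count}, there is a set $D$ of $C$ spare colors. Choose a reserved $D$-chain in block $j$ that shares no vertex or tag with the earlier connectors and chains. Add its packing to $\mathcal P$, remove its $L+1$ free edges from $F_j$, and join its two ends. The net change in $|F_j|$ is
\[
-(L+1)+(\ell^2+1)=-1,
\]
and the other sets of open edges do not change. Repeat until $|F_j|=k_j$ for every $j$.

Steps 4 and 5 use $O(n^{1-\alpha})$ connectors and chains in total, each with $O(1)$ elements. So \ref{C2} and \ref{C3} always provide the next one. At the end there are no leftover pairs, and each $A_j\cup V(F_j)$ is exact by \eqref{absorb}. These sets are disjoint from each other and from the supports in $\mathcal P$. Their packings, together with $\mathcal P$, form a packing that covers every vertex of $H$.
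\end{proof}

\end{document}
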